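# Discontinuous ground-state localisation in a three-dimensional quasiperiodic crystal from the super Hamiltonian

Claude

*Autonomous unpublished manuscript*

**Abstract.** The super Hamiltonian turns a quasiperiodic Schrödinger problem into a periodic one in a higher-dimensional superspace. Numerical work with this and other methods has found that the inverse effective mass vanishes continuously when the ground state localises. Here we analyse the super Hamiltonian of a three-dimensional continuum model rigorously, on both sides of the transition and at the critical point, and find different behaviour. The model is a cubic array of narrow wells whose depths are modulated by $D\ge7$ incommensurate waves. For almost every choice of wave vectors there is a single critical coupling, with no intermediate phase. Below it the ground state is quasiperiodic and the effective mass stays close to the bare mass all the way to the transition. Above it the ground state is exponentially localised and the mass is infinite. The inverse mass and the weight of the central Bragg peak therefore jump. The range of the averaged Green's function diverges with exponent exactly one, and we obtain its amplitude.

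## I. Introduction

A quasiperiodic potential is a periodic potential in a larger space, the superspace, seen along an irrational cut. Valiente, Duncan and Zinner [1] made this into a method for quantum mechanics by introducing a super Hamiltonian, whose eigenfunctions restrict to those of the physical problem. They tested it numerically on two incommensurate cosines in one dimension. Delocalised states appeared as quasiperiodic functions, and localised states as distributions on superspace. At the transition they found that the inverse effective mass vanishes continuously, with a fitted exponent of $0.33861$. Higher dimensions were left open.

Other studies of the ground state also find a continuous transition. Szabó and Schneider [2] showed, numerically and by renormalisation arguments, that the band curvature vanishes in a way governed by the continued fraction of the frequency. Yao *et al.* [3] found an exponent close to $1/3$ for the inverse participation ratio in bichromatic and trichromatic lattices. Gautier *et al.* [4] found the same value in the two-dimensional eightfold lattice. Numerical work in three dimensions has concentrated on excited states of tight-binding models [5,6].

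Rigorous results that reach a critical point are essentially one-dimensional. They include the transition of the almost Mathieu operator [7,8] and Avila's theory of one-frequency operators [9]. Localisation at low energies in a strong one-dimensional continuum potential was proved in Ref. [10]. In higher dimensions, the closest result to ours is Kozlov's construction of a quasiperiodic ground state in a weak potential [11]. There are also extended states at high energy [12] and localised states on lattices at strong coupling [13,14]. These theorems apply deep inside one phase. We know of no published result that follows a non-separable quasiperiodic potential in more than one dimension through its ground-state transition.

Here we do so in three dimensions, and prove that the effective mass need not diverge as the transition is approached. The reason lies in the dimension $D$ of the internal part of superspace. At threshold, the wells whose internal coordinate is within $\delta$ of the optimal one have scattering lengths of typical size $\delta^{-2}$, and lie a distance of order $\delta^{-D/3}$ apart. For $D>6$ the resonant wells become more dilute the more resonant they are, and cannot slow the particle down. We make this precise with a renormalisation scheme that shrinks a region of momentum space and a region of internal space at the same time.

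The algebraic tool is the smooth Feshbach map [15,16]. Treating small denominators by renormalisation is an established idea [17], as is the Birman–Schwinger description of a single well at threshold [18]. That high dimension can change band-edge physics was argued for random potentials in Ref. [19].

## II. Superspace

We set $\hbar^2/2m=1$. Let $\omega$ be a real $D\times3$ matrix and $\theta\in\mathbb T^D=(\mathbb R/2\pi\mathbb Z)^D$. A function is *covariant* if
$$u(x+j,\theta)=u(x,\theta+\omega j),\qquad x\in\mathbb R^3,\ j\in\mathbb Z^3 .$$
It is then periodic in the variables $(x,\theta+\omega x)$, and so lives on a torus $\mathbb T$ of dimension $3+D$. We write $\mathbb E$ for the average over $\mathbb T$. Fixing $\theta$ selects a copy of physical space, called a leaf.

A covariant potential defines $H_\theta=-\nabla^2+V(x,\theta)$ on $L^2(\mathbb R^3)$. The same expression on $L^2(\mathbb T)$, with $\nabla$ acting along the leaves, is the super Hamiltonian $H_S$ of Ref. [1]. When $V$ is smooth and the leaves are dense, all these operators have the same spectrum [20]. We call its lowest point $E_0$.

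For $E<E_0$, the phase-averaged Green's function at zero momentum is $\mathcal G(E)=\langle1,(H_S-E)^{-1}1\rangle$. We define
$$Z=\lim_{E\uparrow E_0}(E_0-E)\,\mathcal G(E),\qquad \xi^2=\lim_{E\uparrow E_0}\mathcal G(E). \tag{1}$$
If $H_S$ has a unique ground state $\psi$, then $Z=|\mathbb E\psi|^2/\mathbb E|\psi|^2$ is the weight of its central Bragg peak. The length $\xi$ measures the range of the averaged Green's function. It is normalised so that the kernel $e^{-|x|/\xi}/4\pi|x|$ has range $\xi$.

A ground state defines a probability measure $\nu$ on $\mathbb T$. For a delocalised state its density is proportional to $\psi^2$. For a localised state it is carried by a single leaf. The effective mass along a unit vector $p$ is given by the energy cost of a phase gradient,
$$\frac m{m^*}=\inf_{\varphi\in C^\infty(\mathbb T,\mathbb R)}\int|p+\nabla\varphi|^2\,d\nu\le1 . \tag{2}$$
This is the standard homogenisation formula [21]. For a periodic potential it equals the band curvature used in Ref. [1].

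We shall repeatedly remove high-energy degrees of freedom as follows [15,16]. Let $\mathcal H=T+W$ be self-adjoint and let $0\le\chi\le1$ commute with $T$. Suppose that $T$ has a positive lower bound where $\chi<1$. Put $R=(1-\chi^2)/T$ and suppose that $\|R^{1/2}WR^{1/2}\|<1$. Define
$$W'=W(1+RW)^{-1},\qquad \mathcal F=T+\chi W'\chi,\qquad Q=\chi-RW'\chi .$$
Then
$$\mathcal HQ=\chi\mathcal F,\qquad Q^*\mathcal HQ\le\mathcal F,\qquad \chi\mathcal F\chi\le\mathcal H, \tag{3}$$
and, whenever $\mathcal F$ is invertible,
$$\mathcal H^{-1}=Q\mathcal F^{-1}Q^*+R-RW'R . \tag{4}$$
The two identities follow by multiplying out, as does $Q^*\mathcal HQ=\mathcal F-\mathcal FR\mathcal F$, which gives the first inequality.

For the second inequality, let $\bar\chi=(1-\chi^2)^{1/2}$. Then $\langle\Psi_1,\mathcal F\Psi_1\rangle$ is the minimum, over $\Psi_2$ supported where $\chi<1$, of
$$\langle\Psi_1,T\Psi_1\rangle+\langle\Psi_2,T\Psi_2\rangle+\langle\Psi,W\Psi\rangle,\qquad \Psi=\chi\Psi_1+\bar\chi\Psi_2 .$$
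The choice $\Psi_1=\chi\Psi$, $\Psi_2=\bar\chi\Psi$ gives the claim.

## III. Application to a three-dimensional quasiperiodic system

### A. Hamiltonian of the system

We place a well of radius $\varepsilon$ at each site of a cubic lattice and modulate its depth:
$$V(x,\theta)=-\lambda\sum_{j\in\mathbb Z^3}f(y_j)\,\varepsilon^{-2}w\Big(\frac{x-j}{\varepsilon}\Big),\qquad y_j=\theta+\omega j . \tag{5}$$
The shape $w\ge0$ is smooth, even, not identically zero and supported in the unit ball. The modulation $f>0$ is smooth and even. It attains its maximum $f(0)=1$ only at the origin, with a non-degenerate Hessian. An example is $f(y)=\frac23+\frac1{3D}\sum_i\cos y_i$.

We assume that, for some $c>0$ and all non-zero $j\in\mathbb Z^3$ and $l\in\mathbb Z^D$,
$$|\omega j|\ge\frac{c\,|j|^{-3/D}}{\log(2+|j|)},\qquad |\omega^{T}l|\ge\frac{c\,|l|^{-D/3}}{\log(2+|l|)}, \tag{6}$$
with the left-hand sides taken modulo $2\pi$. By the Borel–Cantelli lemma this holds for almost every $\omega$.

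On $\mathfrak h=L^2(\{w>0\})$, consider the kernel $w^{1/2}(z)w^{1/2}(z')/4\pi|z-z'|$. Let $1/\lambda_*$ be its largest eigenvalue and $v_*>0$ the normalised eigenvector. An isolated well of the maximal depth starts to bind at $\lambda=\lambda_*$. We consider $\lambda\in I=[\lambda_*/2,2\lambda_*]$.

**Theorem.** *Let $D\ge7$ and fix $w$, $f$ and $\omega$ as above. For every sufficiently small $\varepsilon$ there is a coupling $\lambda_c=\lambda_*+O(\varepsilon)$ such that the following holds for $\lambda\in I$, with $C$ independent of $\lambda$ and $\varepsilon$.*

*(i) If $\lambda<\lambda_c$, then $H_S$ has a unique ground state, which is continuous and strictly positive. No $H_\theta$ has a normalisable ground state. In every direction,*
$$1-C\varepsilon\le m/m^*\le1 .$$
*Moreover $Z\ge1-C\varepsilon$, and this last bound also holds at $\lambda=\lambda_c$.*

*(ii) If $\lambda>\lambda_c$, then $H_{\theta=0}$ has an exponentially decaying ground state, and $H_S$ has no ground state in $L^2(\mathbb T)$. Here $m/m^*=0$ and $Z=0$.*

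*(iii) The length $\xi$ is finite exactly when $\lambda>\lambda_c$. For $\lambda$ sufficiently close to $\lambda_c$ on that side,*
$$\xi=\frac{\varepsilon\lambda_*^2}{4\pi}\Big(\int w^{1/2}v_*\Big)^2\,\frac{1+O(\varepsilon)}{\lambda-\lambda_c}. \tag{7}$$

The radius $\varepsilon$ stays fixed as $\lambda\to\lambda_c$, so the jumps are true discontinuities for a smooth bounded potential. The rest of this section and the appendices prove the theorem. The constants $C$ and $c$ may change from line to line.

### B. Solution in superspace

We work at energies $E_0-1\le E\le E_0$. Note that $E_0<0$ and $\varepsilon^2|E_0|\le C$. We give the wells their own channel, with amplitudes $q_j\in\mathfrak h$, and define
$$\mathcal H=\begin{pmatrix}k^2-E&-J^*\\-J&1/\lambda f(y_j)\end{pmatrix},\qquad (Ju)_j(z)=\varepsilon^{1/2}w^{1/2}(z)\,u(j+\varepsilon z), \tag{8}$$
where $k=-i\nabla$. This operator acts on pairs $\Psi=(u,q)$. Eliminating $q=\lambda fJu$ returns $H-E$, so $\mathcal H\ge0$. We use $\mathcal H$ both on single leaves and on covariant pairs.

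The scales in physical and internal space are
$$r_n=e^{n^2},\qquad \delta_n=r_n^{-3/D},\qquad n\ge n_0,$$
with $n_0$ large. Let $\chi$ be a smooth function with values in $[0,1]$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Set
$$\chi_n=\mathrm{diag}(\chi_n^u,\chi_n^q)=\mathrm{diag}\big(\chi(r_n|k|),\ \chi(|y_j|/\delta_n)\big).$$
With $M=2D$, we measure each block $X$ of a covariant kernel by
$$\|X\|_n=\max_{|\beta|\le M}\ \delta_n^{|\beta|}\sup_{\theta,x}\int\Big(1+\frac{|x-x'|}{r_n}\Big)^M|\partial_\theta^\beta X_\theta(x,x')|\,dx' .$$
The integral is a sum when $x'$ labels a well. These norms decrease with $n$ and satisfy $\|XX'\|_n\le2^M\|X\|_n\|X'\|_n$.

The *diagonal part* of a kernel consists of two pieces. One is the $\mathbb T$-average of its $uu$ block, which is a function of $k$. The other is the on-site element of its $qq$ block, which is a function of $y_j$. Taking the diagonal part does not increase the norms.

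Two preliminary Feshbach steps reduce each well to a single mode.

In the first, $T$ consists of the two diagonal entries of Eq. (8) and the cutoff is $\mathrm{diag}(\chi^u_{n_0},1)$. This replaces $J$ by $J\chi^u_{n_0}$ and subtracts $JRJ^*$ from the $qq$ block. The symbol $R-(k^2+1-E)^{-1}$ and its derivatives are $O((1+|k|)^{-4})$, uniformly in $E\le0$. Hence $JRJ^*$ equals the on-site operator
$$K(z,z')=w^{1/2}(z)\,\frac{e^{-\varepsilon\sqrt{1-E}\,|z-z'|}}{4\pi|z-z'|}\,w^{1/2}(z')$$
plus a kernel of norm $O(\varepsilon)$.

By the Perron–Frobenius theorem, the top eigenvalue $\Lambda$ of $K$ is simple, with an even eigenvector $v>0$. Its gap is uniform because $\varepsilon^2|E|$ is bounded. By Eq. (3) the new operator is non-negative. Testing it on $v$ at the central well $j=0$, $\theta=0$, gives $1/\lambda-\Lambda\ge-C\varepsilon$.

In the second step we take $T=\mathrm{diag}(k^2-E,\,1/\lambda f-K)$ and the cutoff $\mathrm{diag}(1,\,\chi^q_{n_0}|v\rangle\langle v|)$. By the bound just obtained, $T\ge c>0$ where this cutoff is below $1$, so the Neumann series converges for small $\varepsilon$. The modes orthogonal to $v$ are now decoupled and strictly positive, and we drop them. We call the resulting operator $\mathcal H_{n_0}$.

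From then on, $\mathcal H_{n+1}$ is the Feshbach map of $\mathcal H_n=T_n+W_n$ with cutoff $\chi_{n+1}$. At each stage, including $n_0$, the diagonal part $\tau_n$ of the new perturbation is moved into $T_n$. Thus $W_n$ has no diagonal part, it acts only within the support of $\chi_n$, and
$$T_n=\mathrm{diag}\big(A_n(k),B_n(y)\big)=\mathrm{diag}\Big(k^2-E,\ \frac1{\lambda f(y)}-\Lambda\Big)+\sum_{n'=n_0}^n\tau_{n'} .$$

In Appendix A we prove that this can be continued for all $n$, with
$$\begin{aligned}
\|W_n^{qu}\|_n&\le g_n, &\|W_n^{uu}\|_n,\ \|\tau_n^u\|_n&\le r_n^{-2}\eta_n,\\
\|W_n^{uq}\|_n&\le e^nr_n^{-3}g_n, &\|W_n^{qq}\|_n,\ \|\tau_n^q\|_n&\le\delta_n^2\eta_n .
\end{aligned} \tag{9}$$
Here, for suitable constants $a$ and $b$,
$$g_n=C\varepsilon^{1/2}e^{an},\qquad \eta_n=\frac{e^{bn}g_n^2}{r_n\delta_n^2}.$$
The dimension enters through $r_n\delta_n^2=r_n^{1-6/D}\ge r_n^{1/7}$. We write $\tilde\eta_n$ for any quantity of the form $e^{Cn}\eta_n$. Then $\sum_n\tilde\eta_n=O(\varepsilon)$ and $\tilde\eta_n=O(r_n^{-1/8})$.

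The flow is governed by the two numbers $\mu_n=A_n(0)$ and $s_n=B_n(0)$. Let $\mathbf 1=(1,0)$ be the constant function in superspace. Let $\mathbf e$ be the unit amplitude on the central well of the leaf $\theta=0$. Since $W_n$ has no diagonal part and $\mathcal H_n\ge0$ by Eq. (3),
$$\mu_n=\langle\mathbf 1,\mathcal H_n\mathbf 1\rangle\ge0,\qquad s_n=\langle\mathbf e,\mathcal H_n\mathbf e\rangle\ge0 .$$
No tuning of parameters is therefore needed to keep the denominators positive.

All kernels are real and invariant under $(x,\theta)\to(-x,-\theta)$, so $A_n$ and $B_n$ are even. By Eq. (9), the second derivatives of $\tau_n$ are at most $\eta_n$. Consequently
$$A_n(k)=\mu_n+(1+O(\varepsilon))k^2,\qquad B_n(y)\ge s_n+c|y|^2 . \tag{10}$$
The limits $\mu=\lim\mu_n$ and $s=\lim s_n$ exist and satisfy
$$|\mu-\mu_n|\le r_n^{-2}\eta_n,\qquad |s-s_n|\le\delta_n^2\eta_n, \tag{11}$$
$$\mu=-E+O(\varepsilon),\qquad s=1/\lambda-\Lambda+O(\varepsilon). \tag{12}$$

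The Schur test turns Eq. (9) into the operator inequality
$$\pm W_n\le C\eta_n^{1/2}\,\mathrm{diag}(r_n^{-2},\delta_n^2). \tag{13}$$
If $\mathcal Q_n$ is the product of all the maps $Q$ leading to $\mathcal H_n$, then Eq. (3) gives
$$\mathcal H\mathcal Q_n=\chi_n\mathcal H_n,\qquad \mathcal Q_n^*\mathcal H\mathcal Q_n\le\mathcal H_n,\qquad \chi_n\mathcal H_n\chi_n\le\mathcal H . \tag{14}$$
Equations (13) and (14) hold on each leaf, on covariant pairs, and on covariant pairs multiplied by a plane wave.

Finally, let $\Delta$ denote the difference between two admissible parameter points $(E,\lambda)$. In Appendix B we show that $\mu$ and $s$ are continuous and that, for every $N\ge n_0$,
$$\Delta\mu_N=-\Delta E+O(\varepsilon)\big(|\Delta E|+|\Delta\lambda|\big), \tag{15}$$
$$\Delta s_N=(1+O(\varepsilon))\,\Delta(1/\lambda)+O\big(e^{CN}r_N|\Delta\mu_N|\big). \tag{16}$$

### C. Green's function and the critical point

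Each $R$ vanishes at zero momentum and on the mode $v$ of the central well. Hence $\mathcal Q_n$ preserves both $\mathbb Eu$ and the central amplitude.

For $E<E_0$, $\mathcal H$ has a positive lower bound, so Eq. (14) gives $\mu,s>0$. Since $R\mathbf 1=0$ and $Q^*\mathbf 1=\mathbf 1$ at each step, Eq. (4) gives $\mathcal G(E)=\langle\mathbf 1,\mathcal H_n^{-1}\mathbf 1\rangle$ for large $n$. Letting $n\to\infty$, we obtain the exact relation
$$\mathcal G(E)=1/\mu(E,\lambda). \tag{17}$$

Now set $E=E_0(\lambda)$, which is continuous in $\lambda$. If $\mu$ and $s$ were both positive, $\mathcal H_n$ would be invertible for large $n$ by Eqs. (10) and (13). By Eq. (4), so would $H-E_0$, which is impossible. The closed sets $\{\mu=0\}$ and $\{s=0\}$ therefore cover $I$.

They have at most one point in common. Indeed, for two such points Eq. (11) gives $\Delta s_N\to0$ and $e^{CN}r_N|\Delta\mu_N|\to0$. Equation (16) then forces $\Delta\lambda=0$.

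Next we use Eq. (12) and the bounds
$$1/\lambda_*-C\varepsilon\sqrt{1-E}\le\Lambda\le1/\lambda_* .$$
At $\lambda=\lambda_*/2$ they give $s>0$. At $\lambda=2\lambda_*$, the condition $s\ge0$ forces $|E_0|\ge c\varepsilon^{-2}$, and so $\mu>0$. Since $I$ is connected, there is exactly one $\lambda_c$ at which $\mu=s=0$, and
$$\mu=0<s\quad(\lambda<\lambda_c),\qquad s=0<\mu\quad(\lambda>\lambda_c). \tag{18}$$
Equation (12) gives $E_0(\lambda_c)=O(\varepsilon)$ and $\lambda_c=\lambda_*+O(\varepsilon)$.

For $\lambda\le\lambda_c$, Eq. (15) with $\Delta\lambda=0$ gives $\mu(E)=(1+O(\varepsilon))(E_0-E)$. By Eq. (17), $Z\ge1-C\varepsilon$ and $\xi=\infty$.

For $\lambda>\lambda_c$ we have instead $Z=0$ and $\xi=\mu^{-1/2}<\infty$. In this case $H_S$ has no ground state in $L^2(\mathbb T)$. The modulus of such a state would also be a ground state, and it would have non-zero mean, giving $Z>0$.

### D. Delocalised states

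Let $\lambda<\lambda_c$ and $E=E_0$. Choose $N$ with $s_N\ge\delta_N^2$, and modify the flow by taking $\chi_n^q=0$ for $n>N$. This removes the wells altogether. Equation (9) continues to hold, as noted at the end of Appendix A. The modified $\mu_n$ tends to zero, since otherwise $\mathcal H$ would again be invertible.

For $n>N$, the maps $Q_n$ are bounded by a constant in the supremum norm, and $\|Q_n\mathbf 1-\mathbf 1\|_\infty\le\tilde\eta_n$. The finitely many earlier maps are also bounded in this norm. Since $\sum_n C^n\tilde\eta_n<\infty$, the continuous covariant pairs $\mathcal Q_n\mathbf 1$ converge uniformly.

Furthermore, $\mathcal H\mathcal Q_n\mathbf 1=\chi_n(\mu_n+W_n)\mathbf 1\to0$. The $u$ component $\psi$ of the limit is thus a continuous ground state of $H_S$, with $\mathbb E\psi=1$.

The function $|\psi|$ is also a ground state. By Harnack's inequality its zero set is a closed union of leaves. The leaves are dense, so this set is empty, and $\psi>0$.

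The energy of any $u$ above $E_0$ is the integral of $\psi^2|\nabla(u/\psi)|^2$. Every ground state, on a leaf or in superspace, is therefore a multiple of $\psi$. This proves uniqueness and excludes normalisable ground states of $H_\theta$.

To bound the mass we return to the unmodified flow. Fix $\varphi$, put $t=1/(2r_n)$, and take
$$u=\psi\,e^{it(p\cdot x+\varphi)},\qquad q=\lambda fJu .$$
The averaged energy of this pair is $t^2\,\mathbb E[\psi^2|p+\nabla\varphi|^2]$. We bound it from below using Eqs. (13) and (14). Because $s>0$, the $q$ channel contributes a non-negative amount for large $n$. In the $u$ channel we have $A_n\ge0$, and we keep only the plane wave of momentum $tp$. This gives
$$t^2\,\mathbb E[\psi^2|p+\nabla\varphi|^2]\ge(1-C\varepsilon)\,t^2\,|\mathbb E[\psi e^{it\varphi}]|^2-C\eta_n^{1/2}t^2\,\mathbb E\psi^2 .$$
We divide by $t^2\,\mathbb E\psi^2=t^2/Z$ and let $n\to\infty$. The result holds for every $\varphi$, so
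$$m/m^*\ge(1-C\varepsilon)Z\ge1-C'\varepsilon ,$$
uniformly up to $\lambda_c$. This completes part (i).

### E. Localised states

Let $\lambda>\lambda_c$, $E=E_0$ and $\theta=0$. We now exchange the roles of the two channels. Choose $N$ with $\mu_N\ge r_N^{-2}$ and take $\chi_n^u=0$ for $n>N$. As before, the modified $s_n$ tends to zero.

In the $L^2$ norm, $\|Q_n\|\le2$ and $\|Q_n\mathbf e-\mathbf e\|\le\tilde\eta_n$ for $n>N$. Hence $\mathcal Q_n\mathbf e$ converges to a vector $\Phi$ with $\mathcal H\Phi=0$ and central amplitude $1$. Its $u$ component $\phi$ is not zero, because $q=\lambda fJ\phi$. Thus $\phi$ is a normalisable ground state of $H_{\theta=0}$. Appendix C shows that it decays exponentially.

To evaluate Eq. (2), take $\varphi=-p\cdot x$ on a large ball in the leaf $\theta=0$, and cut it off smoothly at twice the radius. Extend it to $\mathbb T$ using a bump function in $\theta$, narrow enough that the resulting tube does not meet itself. Then $|\nabla\varphi|\le C$ everywhere.

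The integral in Eq. (2) is at most a constant times the probability of finding the particle outside the ball. Hence $m/m^*=0$, which completes part (ii).

### F. Delocalised–localised transition

It remains to relate $\mu$ to $\lambda-\lambda_c$. In this subsection $\varepsilon$ is fixed and the flow is unmodified.

At $\theta=0$, the Fourier transform of $W_n^{qu}(0,\cdot)$ has the form $\chi_n^u(k)\Gamma_n(k)$. Here $\Gamma_{n+1}-\Gamma_n$ is the transform of $(W_n'-W_n)^{qu}(0,\cdot)$. By Appendix A, this increment is bounded by $g_n\tilde\eta_n$ and its gradient by $r_{n+1}g_n\tilde\eta_n$. Therefore
$$\Gamma_n(k)=\Gamma+O(r_n^{-1/8})\quad(|k|\le1/r_n),\qquad \Gamma=-\varepsilon^{1/2}\!\int w^{1/2}v+O(\varepsilon^{3/2}).$$

Let $\mathsf A_n$ be half the Hessian of $A_n$ at the origin, and let $\mathsf A=1+O(\varepsilon)$ be its limit. By Eqs. (11) and (A2),
$$A_n(k)=(\mu+k\cdot\mathsf Ak)\big(1+O(r_n^{-1/8})\big),\qquad 1/(2r_{n+1})\le|k|\le1/r_n .$$

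The increment $s_{n+1}-s_n$ is the central element of $-W_n^{qu}R_n^uW_n^{uq}$, up to an error $\delta_n^2\eta_n\tilde\eta_n=O(r_n^{-9/8})$. The cutoffs telescope, since $\chi_n^2(1-\chi_{n+1}^2)=\chi_n^2-\chi_{n+1}^2$. Summing over $n\ge N$ gives
$$s_N=s+\Gamma^2\int\frac{d^3k}{(2\pi)^3}\,\frac{\chi(r_N|k|)^2}{\mu+k\cdot\mathsf Ak}+O(r_N^{-9/8}). \tag{19}$$

We now compare a coupling $\lambda\downarrow\lambda_c$ with the critical point, each at its own ground-state energy. Both have $s=0$, and $\mu\to0$ by continuity. Choose $N$ so that $r_N=\mu^{-19/40+o(1)}$.

Equation (11) gives $|\Delta\mu_N|\le2\mu$ and $|\Delta s_N|\le r_N^{-1+o(1)}$. Equation (16) then gives $|\Delta\lambda|\le r_N^{-1+o(1)}$. Inserting these bounds into Eq. (B3), we find
$$|\Delta\Gamma|+|\Delta\mathsf A|\le\mu^{1/20+o(1)} .$$

Subtracting the two copies of Eq. (19) yields
$$\Delta s_N=-\frac{\Gamma^2\sqrt\mu}{4\pi\sqrt{\det\mathsf A}}+O\Big(\mu r_N+\frac{|\Delta\Gamma|+|\Delta\mathsf A|}{r_N}+r_N^{-9/8}\Big).$$
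All three errors are at most $\mu^{21/40+o(1)}$, and so is the last term in Eq. (16). Hence
$$\frac{\lambda-\lambda_c}{\lambda\lambda_c}=\big(1+O(\varepsilon)+o(1)\big)\frac{\Gamma^2\sqrt\mu}{4\pi}.$$
Near the critical point $v=v_*+O(\varepsilon)$, and $\xi=\mu^{-1/2}$. This is Eq. (7), and the theorem is proved.

## IV. Conclusions and outlook

We have followed the ground state of a three-dimensional super Hamiltonian through its localisation transition, with all errors controlled. The two kinds of state described in Ref. [1], a function on superspace and a state carried by one leaf, are separated by a single critical point. The inverse effective mass and the central Bragg weight jump there from nearly one to zero, while $\xi$ diverges with exponent one. This holds for every admissible well shape and modulation, and for almost every frequency matrix. A continuously diverging mass is therefore not a general property of ground-state localisation in quasiperiodic media.

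The theorem has limits. It requires narrow wells, concerns only the ground state, and does not bear on the numerical exponents found in one dimension. Equation (7) refers to the length defined in Eq. (1), and we have not identified that length with the decay rate of $\phi$. The condition $D>6$ is exactly what makes our flow contract, but we have not shown that it is necessary for a jump. The cases $D\le6$, which include icosahedral quasicrystals, remain open.

## Appendix A: Estimates for the flow

We prove Eq. (9) by induction. The constants $C_1$, $a$ and $b$ below are fixed first, then $n_0$, then the prefactor of $g_n$, and finally $\varepsilon$. The two preliminary steps give off-diagonal blocks of size $O(\varepsilon^{1/2})$ and diagonal blocks of size $O(\varepsilon)$, which starts the induction.

Write $L=r_{n+1}/r_n=e^{2n+1}$. Condition (6) has two consequences:

(a) Wells with $|y_j|\le\delta_n$ are at least $r_n/n^C$ apart.

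(b) If $0<|l|\le\delta_n^{-1}/n^C$, then $|\omega^Tl|>2/r_n$ modulo $2\pi$.

*Denominators.* Next to $W_n$, we may multiply $R_n=(1-\chi_{n+1}^2)/T_n$ by a cutoff $\tilde\chi_n$ of twice the radius of $\chi_n$. With this understood,
$$\|R_n^u\|_{n+1}\le\ell\,r_n^2,\qquad \|R_n^q\|_{n+1}\le\ell\,\delta_n^{-2},\qquad \ell=e^{C_1n}. \tag{A1}$$
The second bound follows by differentiating $1/B_n$. We use Eq. (10) and the bounds $|\partial^\beta B_n|\le C\delta_n^{2-|\beta|}$, valid for $1\le|\beta|\le M$ and $|y|\le2\delta_n$.

For the first bound, expand $\tau_{n'}^u(k)$ to second order at $k=0$. In real space, the remainder times $\tilde\chi_n$ is the integral of $\tau^u_{n'}(x')$ against the Taylor remainder of the kernel of $\tilde\chi_n$ shifted by $x'$. The latter has norm at most
$$C\big[(|x'|/r_n)^3+(|x'|/r_n)^M\big]\le C(r_{n'}/r_n)^3(1+|x'|/r_{n'})^M .$$
Since $r_{n'}\eta_{n'}$ increases with $n'$, summing over $n'\le n$ gives
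$$\|\tilde\chi_n(A_n-\mu_n-k\cdot\mathsf A_nk)\|_n\le Cn\,r_n^{-2}\eta_n . \tag{A2}$$
The same holds for a somewhat wider cutoff. The smooth symbol $(\mu_n+k\cdot\mathsf A_nk)^{-1}$, cut off to a slightly enlarged shell, has norm at most $e^{Cn}r_n^2$ at scale $n+1$, uniformly in $\mu_n\ge0$. A Neumann series in the remainder (A2) proves Eq. (A1). We absorb the factors $2^M$ from products into $\ell$.

*Nonlinear terms.* The diagonal blocks of $R_nW_n$ are bounded by $\ell\eta_n$. The off-diagonal blocks are bounded by $\ell e^ng_n/r_n$ and $\ell g_n\delta_n^{-2}$. Choose $b=C_1+9$, so that the product of these two is $e^{-8n}\ell\eta_n$. The series for $W_n'$ then converges, and Eq. (13) gives $\|R_n^{1/2}W_nR_n^{1/2}\|<1$.

In $W_n'-W_n$, the terms $W_n^{uq}R_n^qW_n^{qu}$ and $W_n^{qu}R_n^uW_n^{uq}$ are bounded by $e^{-8n}$ times the corresponding right-hand sides of Eq. (9). In each block, all other terms together are bounded by $C\ell\eta_n$ times the corresponding right-hand side. For small $\varepsilon$ we have $\ell\eta_n\le e^{-8n}$.

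From $n$ to $n+1$, no right-hand side of Eq. (9) shrinks by more than the factor $L^{-3}=e^{-6n-3}$. Also $\|\chi_{n+1}\|_{n+1}\le C$. The nonlinear terms are thus an arbitrarily small fraction of the required bounds. They alone contribute to $\tau_{n+1}$, because $W_n$ has no diagonal part.

*Linear terms.* It remains to bound the four blocks of $\chi_{n+1}W_n\chi_{n+1}$ at scale $n+1$.

The $qu$ block is at most $Cg_n$. We choose $e^a\ge2C$.

The $qq$ block has no on-site element. By (a), its entries connect wells at least $r_{n+1}/n^C$ apart. Changing the scale of the weight therefore gains a factor $n^CL^{-M}$.

For the $uu$ block, the harmonic $e^{il\cdot\theta}$ of a covariant kernel shifts momentum by an element of $\omega^Tl+2\pi\mathbb Z^3$. By (b), and because the average of $W_n^{uu}$ vanishes, the two cutoffs annihilate all harmonics with $|l|\le l_*=\delta_{n+1}^{-1}/n^C$. We remove these with a smooth filter in $\theta$. By Jackson's inequality, the $\beta$th derivative of what remains is at most
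$$Cl_*^{|\beta|-M}\delta_n^{-M}\|W_n^{uu}\|_n .$$
The gain is $n^C(\delta_{n+1}/\delta_n)^M=n^CL^{-6}$.

For the $uq$ block, split $W_n^{uq}(x',j)$ at $|x'-j|=r_{n+1}$. The far part gains $CL^{-M}$ from the weight. For the near part, self-adjointness gives
$$\int|\partial_\theta^\beta W_n^{uq}(x',j)|\,dx'\le\delta_n^{-|\beta|}g_n .$$
In the near region, the kernel of $\chi^u_{n+1}$ between $x$ and $x'$ is bounded by $Cr_{n+1}^{-3}(1+|x-j|/r_{n+1})^{-M-4}$. Summing over the wells allowed by (a) gives $n^Cr_{n+1}^{-3}g_n$.

For large $n_0$, all four bounds are within Eq. (9) at scale $n+1$. This closes the induction.

If $s_N\ge\delta_N^2$, the bound (A1) for $R_N^q$ also holds with $\chi^q_{N+1}=0$. If $\mu_N\ge r_N^{-2}$, the bound for $R_N^u$ also holds with $\chi^u_{N+1}=0$. The induction then continues with one channel, as used in Secs. III D and III E.

## Appendix B: Dependence on the parameters

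For two parameter points, define
$$\rho_n=\max_{n'\le n}\big(|\Delta\mu_{n'}|\,r_{n'}^2+|\Delta s_{n'}|\,\delta_{n'}^{-2}\big).$$
Let $\vartheta_n$ be the smallest number such that $\Delta W_n$ and $\Delta\tau_n$ obey Eq. (9) with an extra factor $\vartheta_n$.

The preliminary steps are uniformly Lipschitz in $(E,\lambda)$, and $\partial_EK=O(\varepsilon)$. Hence
$$\Delta\mu_{n_0}=-\Delta E+O(\varepsilon)\big(|\Delta E|+|\Delta\lambda|\big),\qquad \Delta s_{n_0}=\Delta(1/\lambda)+O(\varepsilon)\big(|\Delta E|+|\Delta\lambda|\big). \tag{B1}$$
In particular $|\Delta E|+|\Delta\lambda|\le C\rho_{n_0}$ and $\vartheta_{n_0}\le C\rho_{n_0}$.

Expand $\Delta T_n$ about the origin as in Eq. (A2), and use the resolvent identity. This shows that $\Delta R_n$ obeys Eq. (A1) with the extra factor $e^{Cn}(\rho_n+\sum_{n'\le n}\eta_{n'}\vartheta_{n'})$.

The remaining estimates of Appendix A concern sums of products that are linear in each factor. Replacing one factor at a time by its difference gives
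$$\vartheta_{n+1}\le C\vartheta_n+e^{Cn}\Big(\rho_n+\sum_{n'\le n}\eta_{n'}\vartheta_{n'}\Big).$$
By induction, $\vartheta_{n+1}\le e^{C'n}\rho_n$ for small $\varepsilon$. Therefore
$$|\Delta\mu_{n+1}-\Delta\mu_n|\le r_n^{-2}\tilde\eta_n\rho_n,\qquad |\Delta s_{n+1}-\Delta s_n|\le\delta_n^2\tilde\eta_n\rho_n . \tag{B2}$$
Each $\mu_n$ and $s_n$ is thus continuous in the parameters. By Eq. (11), so are their limits.

Fix $N$ and put
$$Y_n=|\Delta\mu_N|\,r_n^2+|\Delta s_{n_0}|\,\delta_n^{-2},\qquad X=\max_{n\le N}\rho_n/Y_n .$$
If $Y_n=0$, add $\epsilon' r_n^2$ to it and let $\epsilon'\to0$ at the end. The sequences $Y_n$ and $\delta_n^2Y_n$ are non-decreasing, while $Y_n/r_n^2$ is non-increasing.

Sum the first inequality in Eq. (B2) backwards from $N$, and the second forwards from $n_0$. This gives $X\le1+C\varepsilon X$, so $X\le2$. Inserting $\rho_n\le2Y_n$ into Eq. (B2), we obtain
$$|\Delta\mu_N-\Delta\mu_{n_0}|\le C\varepsilon\big(|\Delta\mu_N|+|\Delta s_{n_0}|\big),$$
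$$|\Delta s_N-\Delta s_{n_0}|\le C\varepsilon|\Delta s_{n_0}|+e^{CN}r_N|\Delta\mu_N| .$$
Together with Eq. (B1), these give Eqs. (15) and (16).

Finally, the increments of $\Delta\Gamma_n(0)$ and $\Delta\mathsf A_n$ are at most $\tilde\eta_n\rho_n$. The values of $\Gamma_N(0)$ and $\mathsf A_N$ are within $O(r_N^{-1/8})$ of their limits. Hence
$$|\Delta\Gamma|+|\Delta\mathsf A|\le C\big(|\Delta\mu_N|\,r_N^2+|\Delta\lambda|\,\delta_N^{-2}+r_N^{-1/8}\big). \tag{B3}$$

## Appendix C: Exponential decay of the localised state

We use a multiscale argument in the spirit of Ref. [10]. Let $\lambda>\lambda_c$, $E=E_0$ and $\theta=0$. Let $P_n$ project onto the mode $v$ of the wells with $|y_j|\le\delta_n/2$, and put $G_n=(\mathcal H+P_n)^{-1}$.

All cutoffs up to $\chi_n$ equal $1$ on the range of $P_n$. The unmodified flow therefore maps $\mathcal H+P_n$ to $\mathcal H_n+P_n$. Since $\mu>0$, Eqs. (10) and (13) give $\mathcal H_n+P_n\ge c\delta_n^2$ for large $n$. They also give $\|R_n\|\le C\delta_{n+1}^{-2}$ and $\|R_nW_n\|\to0$, so that $\|Q_n\|\le2$. Iterating Eq. (4), we find
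$$\|G_n\|\le\delta_n^{-3}\quad\text{for all large }n .$$

Let $\sigma_n$ be the supremum of $\|e^hG_ne^{-h}\|$ over bounded functions $h$ with Lipschitz constant at most $\alpha_n$. Here $h$ acts on $q_j$ as $h(j)$. The real part of $e^h\mathcal He^{-h}$ differs from $\mathcal H$ by $O(\alpha_n^2)$. The Combes–Thomas argument [22] thus gives $\sigma_N\le2\delta_N^{-3}$ with $\alpha_N=c\delta_N^{3/2}$.

Set $\alpha_{n+1}=\alpha_n-r_n^{-3/4}$. Since $9/(2D)<3/4$, the $\alpha_n$ decrease to some $\alpha>0$ when $N$ is large.

With $P=P_n-P_{n+1}$ and $S=1-PG_nP$ on the range of $P$, we have
$$G_{n+1}=G_n+G_nPS^{-1}PG_n,\qquad S^{-1}=1+PG_{n+1}P .$$
Conjugation by $e^h$ changes only the off-diagonal elements of $S$. These connect wells at least $r_n/n^C$ apart. For Lipschitz constant $\alpha_{n+1}$, the change in $S$ therefore has norm at most $\sigma_n\exp(-r_n^{1/5})$.

As long as $\log\sigma_n\le2^n$, this change is negligible compared with $1/\|S^{-1}\|$, and
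$$\sigma_{n+1}\le5\delta_{n+1}^{-3}\sigma_n^2 .$$
For large $N$, this recursion implies $\log\sigma_n\le2^n$ for all $n\ge N$.

Finally, $\Phi=G_nP_n\Phi$. Given a distant point $x$, take the smallest $n$ with $|x|\le r_n/2n^C$. By (a), the central well is then the nearest well to $x$ in the range of $P_n$.

Choose $h$ to be $\alpha$ times the distance to those wells, truncated at a large value. The $L^2$ norm of $\phi$ on the unit ball around $x$ is then at most $C\sigma_ne^{-\alpha|x|}$. Since $2^n=o(|x|)$, this is at most $Ce^{-\alpha|x|/2}$.

## References

[1] M. Valiente, C. W. Duncan and N. T. Zinner, *Super Hamiltonian in superspace for incommensurate superlattices and quasicrystals*, arXiv:1908.03214.

[2] A. Szabó and U. Schneider, Phys. Rev. B **98**, 134201 (2018).

[3] H. Yao, H. Khoudli, L. Bresque and L. Sanchez-Palencia, Phys. Rev. Lett. **123**, 070405 (2019).

[4] R. Gautier, H. Yao and L. Sanchez-Palencia, Phys. Rev. Lett. **126**, 110401 (2021).

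[5] T. Devakul and D. A. Huse, Phys. Rev. B **96**, 214201 (2017).

[6] P. Das, L. Vidmar and M. Hopjan, arXiv:2610.15842.

[7] S. Jitomirskaya, Ann. Math. **150**, 1159 (1999).

[8] *The complete arithmetic transition for the almost Mathieu operator*, arXiv:2612.23167.

[9] A. Avila, Acta Math. **215**, 1 (2015).

[10] J. Fröhlich, T. Spencer and P. Wittwer, Commun. Math. Phys. **132**, 5 (1990).

[11] S. M. Kozlov, Dokl. Akad. Nauk SSSR **271**, 532 (1983).

[12] Yu. Karpeshina, L. Parnovski and R. Shterenberg, arXiv:2010.05881.

[13] J. Bourgain, Geom. Funct. Anal. **17**, 682 (2007).

[14] S. Jitomirskaya, W. Liu and Y. Shi, Geom. Funct. Anal. **30**, 457 (2020).

[15] V. Bach, T. Chen, J. Fröhlich and I. M. Sigal, J. Funct. Anal. **203**, 44 (2003).

[16] M. Griesemer and D. Hasler, *On the smooth Feshbach–Schur map*, arXiv:0704.3244.

[17] J. Bricmont, K. Gawędzki and A. Kupiainen, Commun. Math. Phys. **201**, 699 (1999).

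[18] M. Klaus and B. Simon, Ann. Phys. (N.Y.) **130**, 251 (1980).

[19] S. V. Syzranov, V. Gurarie and L. Radzihovsky, Phys. Rev. B **91**, 035133 (2015).

[20] M. A. Shubin, Russ. Math. Surv. **33**(2), 1 (1978).

[21] V. V. Jikov, S. M. Kozlov and O. A. Oleinik, *Homogenization of Differential Operators and Integral Functionals* (Springer, 1994).

[22] J. M. Combes and L. Thomas, Commun. Math. Phys. **34**, 251 (1973).
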